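\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\title{On the lower deviations of the spectral norm of symmetric random matrices with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the spectral norm of an $N\times N$ real symmetric Wigner matrix with sub-Gaussian entries of variance $\sigma^2/N$ is at most $\sigma(2-\eps)$ with probability $\exp(-(1/12+o(1))N^2\eps^3)$, in the whole range $N^{-2/3}\ll\eps\ll1$. For the largest eigenvalue the constant is $1/24$. The entries may be discrete and non-symmetrically distributed. As a consequence, both probabilities are at most $2\exp(-cN^2\eps^3)$ for all $N$ and all $0<\eps\le1$. For i.i.d.\ entries, this bound holds at each of the two edges of the spectrum if and only if the entries are sub-Gaussian.
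\end{abstract}

\section{Introduction}

By the theorem of Wigner \cite{Wi}, the eigenvalues of a large symmetric matrix with independent entries fill an interval according to the semicircle law. In this paper we determine how unlikely it is that they stop short of the ends of this interval.

Let
$$A_N=\frac1{\sqrt N}\,(a_{ij})_{i,j=1}^N$$
be a real symmetric matrix, where the $a_{ij}$, $i\le j$, are independent random variables such that
\begin{equation}\label{H}
\E a_{ij}=0,\qquad \E a_{ij}^2=\sigma^2\ \ (i<j),\qquad \E a_{ii}^2=\sigma_0^2,\qquad \E\exp(a_{ij}^2/K^2)\le2 .
\end{equation}
The constants $\sigma>0$, $\sigma_0\ge0$ and $K$ are fixed, while the laws of the entries may depend on $i$, $j$ and $N$. We denote by $\lambda_1(A_N)\ge\dots\ge\lambda_N(A_N)$ the eigenvalues and by $\|A_N\|$ the spectral norm. For bounded entries, P\'ech\'e and Soshnikov \cite{PS} proved that for every $\delta>0$
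\begin{equation}\label{old}
\Pb\big(\|A_N\|\le2\sigma-N^{-6/11+\delta}\big)\to0 .
\end{equation}
Our main result gives the logarithmic asymptotics of such probabilities on all scales between $N^{-2/3}$ and $1$.

\begin{theo}\label{mt}
Assume (\ref{H}), and let $\eps_N\to0$ and $N^{2/3}\eps_N\to\infty$. Then
\begin{align}
\log\Pb\big(\|A_N\|\le\sigma(2-\eps_N)\big)&=-\Big(\frac1{12}+o(1)\Big)N^2\eps_N^3,\label{norm}\\
\log\Pb\big(\lambda_1(A_N)\le\sigma(2-\eps_N)\big)&=-\Big(\frac1{24}+o(1)\Big)N^2\eps_N^3.\label{top}
\end{align}
\end{theo}

From Theorem \ref{mt} we obtain an inequality valid in every dimension, which has a converse.

\begin{theo}\label{mt2}
Under (\ref{H}) there is $c>0$ such that for all $N\ge1$ and $0<\eps\le1$
\begin{equation}\label{unif}
\Pb\big(\|A_N\|\le\sigma(2-\eps)\big)\le\Pb\big(\lambda_1(\pm A_N)\le\sigma(2-\eps)\big)\le2\exp(-cN^2\eps^3).
\end{equation}
Conversely, let the $a_{ij}$, $i\le j$, be i.i.d.\ with a fixed centered law of variance $\sigma^2$. If (\ref{unif}) holds for both signs, then this law is sub-Gaussian.
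\end{theo}

\begin{remark}
For $\delta<6/11$, the probability in (\ref{old}) is thus $\exp(-(1+o(1))N^{4/11+3\delta}/(12\sigma^3))$. The range of $\eps_N$ in Theorem \ref{mt} cannot be enlarged. On the scale $N^{-2/3}$ the Tracy--Widom law takes over, and for fixed $\eps$ the rate is not cubic even for Gaussian entries \cite{DM,Ma}.
\end{remark}

\begin{remark}
The proof of Theorem \ref{mt2} shows that, for i.i.d.\ entries, sub-Gaussian tails are also necessary for (\ref{top}) to hold for both $A_N$ and $-A_N$ in the whole range. We do not claim that they are necessary for (\ref{norm}) alone.
\end{remark}

The typical behaviour of $\lambda_1(A_N)$ is well understood. Its fluctuations are of order $N^{-2/3}$ and follow the Tracy--Widom law. This was proved in \cite{TW} for the Gaussian orthogonal ensemble (GOE), by Soshnikov \cite{So} for symmetrically distributed entries, by Erd\H{o}s, Yau and Yin \cite{EYY} without symmetry, and by Lee and Yin \cite{LY} under the optimal tail condition. In particular, $6/11$ in (\ref{old}) can be replaced by $2/3$.

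Deviations on larger scales have been studied mostly in the Gaussian case. Ledoux and Rider \cite{LR} proved (\ref{unif}) for the GOE and other $\beta$-ensembles by means of tridiagonal models. Sharp constants in the tails of these ensembles were obtained by Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK}. For fixed $\eps$, the Gaussian rates follow from the joint density of the eigenvalues, see \cite{DM,Ma,WZ}.

Neither tool is available for general Wigner matrices. Write $\eps=xN^{-2/3}$. By comparison with the GOE, Erd\H{o}s and Xu \cite{EX} proved a bound $Ce^{-cx^3}$ for $x=O((\log N)^{1/3})$. The result closest to ours is due to Bao, Cipolloni, Erd\H{o}s, Henheik and Kolupaiev \cite[Proposition 2.1]{BCEHK}, who proved (\ref{top}) in the same range. These two papers require only finite moments of all orders, and they treat events of polynomially small probability. At the other end, concentration of measure \cite{GZ} gives the speed $N^2$ for fixed $\eps$ and bounded entries, but not the correct power of $\eps$. Theorem \ref{mt} covers all $1\ll x\ll N^{2/3}$.

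Our proof does not use Gaussian lower tail estimates. We place a wall to the right of the spectrum, push it with a prescribed force, and show that its position obeys a law of large numbers. The position is read off from a loop equation (cf.\ \cite{Jo}) at real points behind the wall. Walls are familiar from the Coulomb gas computations of \cite{DM}. Ours is the barrier $\Tr(\zeta-A_N)^{-1}$ of Batson, Spielman and Srivastava \cite{BSS}. We derive the loop equation from the Schur complement formula, as in proofs of the local semicircle law \cite{ESY}. The main difficulty is that the entries are dependent in the presence of the wall, and that one cannot integrate by parts in them. We resample them one at a time instead, in the spirit of Stein's method \cite{Ch}. After two resamplings, the nonlinear errors are Hadamard powers of a positive matrix, and can be bounded by their traces.

Section 2 contains rough bounds that follow from concentration of measure. The theorems are proved in Section 3.

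\section{Preliminary bounds}

By scaling we may take $\sigma=1$. We write $A=A_N$, $\eps=\eps_N$, and
$$\kappa=N^2\eps^3\to\infty,\qquad \eta=\eps^{1/100},\qquad L=\log(1/\eps).$$
All estimates are for sufficiently large $N$. Thus $N\ge\eps^{-3/2}$, $\kappa/\eta\ge N^{1/150}$, and any positive power of $\eta$ absorbs any power of $L$. For a sign $\tau$ and real $z>\lambda_1(\tau A)$, put $m_\tau(z)=N^{-1}\Tr(z-\tau A)^{-1}$.

We use four known results. Let $\rho$ be the semicircle density on $[-2,2]$, and define $\gamma_k$ by $\int_{\gamma_k}^2\rho=(k-1/2)/N$.
\begin{enumerate}
\item \emph{Rigidity} (\cite{EYY}; see \cite[Section 2]{EX} for our assumptions). For every $c>0$, with probability going to 1, $|\lambda_k-\gamma_k|\le N^{c-2/3}\min(k,N+1-k)^{-1/3}$ for all $k$.
\item \emph{Tightness} (\cite[Theorem 1.2]{EX}). If $x_N\to\infty$, then $\Pb(\|A\|>2+x_NN^{-2/3})\to0$.
\item \emph{Talagrand's inequality} \cite{Ta}. A convex 1-Lipschitz function of independent variables with values in $[-L,L]$ deviates from its median by more than $u$ with probability at most $4\exp(-u^2/(16L^2))$.
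\item \emph{The Hanson--Wright inequality} \cite{RV}. If the coordinates of $x$ are distinct off-diagonal entries $a_{ij}$ and $M$ is a deterministic matrix, then for $u>0$, with probability at least $1-2e^{-u}$,
\begin{equation}\label{HW}
|x^TMx-\Tr M|\le C\big(\sqrt u\,\|M\|_{HS}+u\|M\|\big).
\end{equation}
\end{enumerate}

\begin{lemma}\label{rough}
There is an event $\Omega$ with $\Pb(\Omega^c)\le\exp(-\kappa\eta^{-10})$ on which
\begin{equation}\label{trace}
|\Tr A|\le N\eps^{1.44},\qquad \sum_{i,j}a_{ij}^21_{|a_{ij}|>L}\le N^2\eps^{2.88},
\end{equation}
and, for both signs $\tau$,
\begin{align}
m_\tau(z)&\ge1-C\eta^{36}-C\sqrt{(z-2)_+}&&\text{if } z>\lambda_1(\tau A),\label{mlow}\\
m_\tau(z)&\le1+C\eta^7&&\text{if } z\ge\lambda_1(\tau A)+\eta\eps.\label{mup}
\end{align}
\end{lemma}

\begin{proof}
Let $\alpha=\eps^{1.44}$, and let $\tilde A$ be obtained from $A$ by replacing with zero the $a_{ij}$ such that $|a_{ij}|>L$. We have $\E\exp(a_{ij}^21_{|a_{ij}|>L}/(2K^2))\le1+\eps^{10}$. By the Markov inequality, $\|A-\tilde A\|_{HS}\le\alpha\sqrt N/5$ outside an event of probability $\exp(-cN^2\alpha^2)$. This gives the second bound in (\ref{trace}).

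The function $S_r=\lambda_1+\dots+\lambda_r$ is convex and $\sqrt r$-Lipschitz in the Hilbert--Schmidt norm. Since $N\alpha^2\ge N^{-0.92}$, rigidity gives $\sum_k(\lambda_k-\gamma_k)^2=o(N\alpha^2)$ with probability going to 1. Hence the median of $S_r(\tilde A)$ is within $\frac25\alpha\sqrt{rN}$ of $\gamma_1+\dots+\gamma_r$. By Talagrand's inequality, outside an event of probability $CN\exp(-cN^2\alpha^2/L^2)$,
$$|S_r(\pm A)-(\gamma_1+\dots+\gamma_r)|\le\alpha\sqrt{rN},\qquad 1\le r\le N .$$
Let $\Omega$ be the event on which all these bounds hold. Its probability is as claimed because $N^2\alpha^2=\kappa\eta^{-12}$. The case $r=N$ gives the first bound in (\ref{trace}).

For $N\eps^{1.08}\le k\le(N+1)/2$, take $d=\lceil\sqrt{kN\alpha}\,\rceil=o(k)$. Then $(S_{k+d}-S_k)/d\le\lambda_k\le(S_k-S_{k-d})/d$ and $\gamma_{k-d}-\gamma_{k+d}\le CdN^{-2/3}k^{-1/3}\le C\sqrt\alpha$. Applying this to $A$ and $-A$, we find that on $\Omega$
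$$|\lambda_k-\gamma_k|\le C_0\eps^{0.72}\qquad\text{if }\ \min(k,N+1-k)\ge N\eps^{1.08}.$$
Since $2-\gamma_k$ is of order $(k/N)^{2/3}$, this implies $\lambda_1\ge2-C_1\eps^{0.72}$. Discard the indices not covered by the last display and those with $2-\gamma_k\le2(C_0+C_1)\eps^{0.72}$. There are $O(N\eps^{1.08})$ of them, so their contribution to $m_+(z)$ lies between $0$ and $C\eps^{1.08}/(z-\lambda_1)$. For the other indices and $z>\lambda_1$,
$$2-\gamma_k-(C_0+C_1)\eps^{0.72}\le z-\lambda_k\le2-\gamma_k+(z-2)_++C_0\eps^{0.72}.$$
We compare their contribution with $\int\rho(x)(2+u-x)^{-1}dx=1-O(\sqrt u)$, $u\ge0$, and find that it lies between the right side of (\ref{mlow}) and $1+C\eta^{36}$. This proves (\ref{mlow}) and (\ref{mup}) for $\tau=+$. The other sign is symmetric.
\end{proof}

\section{Law of large numbers for the wall}

Let $J=\{+\}$ for (\ref{top}) and $J=\{+,-\}$ for (\ref{norm}). Fix $0<\theta\le1/2$ and set
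$$p=\tfrac12\theta N^2\eps^2,\qquad w=N\eps^3\eta^{-5}.$$
For each $\tau\in J$ we introduce a variable $t_\tau>-2$ and put
$$\zeta_\tau=2+\eps t_\tau,\qquad R_\tau=(\zeta_\tau-\tau A)^{-1},\qquad V_\tau=w(\Tr R_\tau-N),\qquad \Pi_\tau=w\Tr R_\tau^2 .$$
Define $H=\sum_{\tau\in J}(\frac12\theta\kappa t_\tau+V_\tau)$ if $\zeta_\tau>\lambda_1(\tau A)$ for all $\tau\in J$, and $H=+\infty$ otherwise. We consider the probability measure
$$\mu(dA,dt)=Z_\theta^{-1}e^{-H}\,\Pb(dA)\prod_{\tau\in J}dt_\tau,$$
and denote its expectation by $\av{\cdot}$. One may think of $\zeta_\tau$ as the position of a wall, of $p$ as the force pushing it, and of $\Pi_\tau$ as the force with which the eigenvalues push back. Both theorems rest on the following statement.

\begin{prop}\label{lln}
For each $\tau\in J$, we have $t_\tau\to-2\sqrt\theta$ in $\mu$-probability.
\end{prop}

We first record some elementary properties of $\mu$. Constants may depend on $\theta$ from now on. An event holds \emph{with overwhelming probability} if its complement has $\mu$-measure $O(N^{-q})$ for every $q$. Since $Nw=\kappa\eta^{-5}$, we always have $V_\tau\ge-\kappa\eta^{-5}$. On $\Omega$, Lemma \ref{rough} gives
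\begin{equation}\label{V}
V_\tau\ge-\kappa\eta(1+|t_\tau|),\qquad\text{and}\qquad V_\tau\le\kappa\eta\quad\text{if }\zeta_\tau\ge\lambda_1(\tau A)+\eta\eps .
\end{equation}
Restrict the integral defining $Z_\theta$ to $\Omega\cap\{\|A\|\le2+\delta\eps\}$ and $t_\tau\in[2\delta,3\delta]$, with $\delta$ small. By tightness, $Z_\theta\ge e^{-o(\kappa)}$. Hence $\mu(\Omega^c)\le\exp(C\kappa\eta^{-5})\Pb(\Omega^c)$, and $\Omega$ holds with overwhelming probability. The first bound in (\ref{V}) now yields
\begin{equation}\label{Zrough}
-o(1)\le\kappa^{-1}\log Z_\theta\le|J|\theta+o(1),\qquad \av{1_\Omega e^{H/2}}\le e^{C\kappa}.
\end{equation}
We also have the crude bound $\av{\exp(\sum_\tau|t_\tau|+K^{-2}\sum_{i\le j}a_{ij}^2)}\le e^{CN^2}$, so every moment of $t_\tau$ and $a_{ij}$ grows at most polynomially in $N$. On $\Omega$, each summand of $H$ is at least $\frac14\theta\kappa|t_\tau|-C\kappa$. Therefore (\ref{Zrough}) and the Jensen inequality give
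\begin{equation}\label{tight}
\av{|t_\tau|}\le C .
\end{equation}

Given $A$, the density of $\zeta_\tau$ has logarithmic derivative $\Pi_\tau-p$ and vanishes at $\lambda_1(\tau A)$ and at infinity. Let $W\ge0$ be bounded, with a bounded derivative in $\zeta_\tau$. Integration by parts gives
\begin{equation}\label{ibp}
\av{W\,\Pi_\tau}\le p\av W-\av{\partial W/\partial\zeta_\tau}.
\end{equation}
In particular $\av{\Pi_\tau}\le p$. If $W$ vanishes at $t_\tau=-2$, there is no boundary term, and (\ref{ibp}) is an equality whatever the sign of $W$.

\begin{proof}[Proof of Theorem \ref{mt}]
For $\theta,\theta'\in(0,1/2]$, Proposition \ref{lln} gives
$$Z_{\theta'}/Z_\theta=\Big\langle\exp\Big(-\tfrac12(\theta'-\theta)\kappa\sum_\tau t_\tau\Big)\Big\rangle\ge\exp\big(|J|(\theta'-\theta)\sqrt\theta\,\kappa-o(\kappa)\big).$$
Exchanging $\theta$ and $\theta'$ gives an upper bound with $\sqrt{\theta'}$ in place of $\sqrt\theta$. We multiply these bounds along a fine partition of $[\theta_0,\theta]$ and let $\theta_0\to0$, using (\ref{Zrough}). The result is
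\begin{equation}\label{Z}
\kappa^{-1}\log Z_\theta\to\tfrac23|J|\theta^{3/2}.
\end{equation}

Let $\mathcal E=\{\lambda_1(\tau A)\le2-\eps\text{ for all }\tau\in J\}$. Restricting the integral to $\mathcal E\cap\Omega$ and $t_\tau\in[-1+\delta,-1+2\delta]$, and letting $\delta\to0$, we get from (\ref{V})
$$Z_\theta\ge\Pb(\mathcal E\cap\Omega)\exp\big(\tfrac12|J|\theta\kappa-o(\kappa)\big).$$
For $\theta=1/4$, this and (\ref{Z}) give $\limsup\kappa^{-1}\log\Pb(\mathcal E)\le|J|(\frac1{12}-\frac18)=-|J|/24$.

Now let $\theta>1/4$ and $0<\delta<2\sqrt\theta-1$. With $\mu$-probability at least $1/2$, the event $\Omega$ holds and $|t_\tau+2\sqrt\theta|\le\delta$ for all $\tau\in J$. In that case $\mathcal E$ holds as well. By (\ref{V}),
$$Z_\theta\le2\,\Pb(\mathcal E)\exp\big(|J|(\theta^{3/2}+\delta)\kappa\big).$$
Letting $\delta\to0$ and then $\theta\to1/4$, we obtain $\liminf\kappa^{-1}\log\Pb(\mathcal E)\ge-|J|/24$.
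\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
Since (\ref{top}) holds for every admissible sequence $\eps_N$, there is $M\ge1$ such that $\Pb(\lambda_1(\pm A)\le2-\eps)\le\exp(-N^2\eps^3/25)$ whenever $\eps\le1/M$ and $N^2\eps^3\ge M$. For any $\eps\le1$ with $N^2\eps^3\ge M^4$, we apply this to $\eps/M$. If $N^2\eps^3<M^4$, then (\ref{unif}) is trivial for small $c$.

For the converse, let $\nu$ be the law of the entries. For any small $\delta>0$ there is a centered, compactly supported law $\nu'$ with $(1-\delta)\nu'\le\nu$. To obtain it, restrict $\nu$ to a large interval, reduce the mass slightly on one side of the origin, and normalize. For entries of law $\nu'$, the off-diagonal part of $A$ has norm at most $3$ with probability going to 1. For entries of law $\nu$, this event therefore has probability at least $\frac12(1-\delta)^{N^2/2}\ge e^{-cN^2/2}$. If in addition all $a_{ii}\le-2\sqrt N$, then $\lambda_1(A)\le1$. So (\ref{unif}) with $\eps=1$ gives $\nu((-\infty,-2\sqrt N])^N\le2e^{-cN^2/2}$ for large $N$. This is a sub-Gaussian bound on the left tail of $\nu$, and $-A$ gives the right tail.
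\end{proof}

Proposition \ref{lln} will follow from an approximate loop equation under $\mu$. For fixed $y>0$, put
$$z=\zeta_++y\eps,\qquad G=(z-A)^{-1},\qquad h(y)=\frac{m_+(z)-1}{\sqrt\eps},\qquad \xi(y)=\frac{\Tr G^2}{N^2\eps}.$$
Note that $\|G\|\le1/(y\eps)$, and that $h$ is decreasing and convex.

\begin{lemma}\label{loop}
Let $f\in C^1(\mathbb R^2)$ be bounded with bounded gradient, and let $W=f(t_+,h(y))$. Then
\begin{equation}\label{loopeq}
\Big\langle W\Big(h(y)^2-t_+-y-\frac{\theta\,\Pi_+}{y\,p}\Big)\Big\rangle=O\big(\av{\xi(y)+\xi(y)^2}\big)+o\big(1+\av{h(y)^2}\big).
\end{equation}
\end{lemma}

The lemma is proved in Subsections 3.1--3.4. Let us first deduce the proposition from it.

\begin{proof}[Proof of Proposition \ref{lln}]
By symmetry it suffices to treat $t=t_+$. Since $d^{-2}\le2/(d(d+y\eps))$ for $d\ge y\eps$, we have
$$\xi(2y)\le\xi(y)\le\frac{2\,(h(y)-h(2y))}{y\sqrt\kappa}.$$
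Take $W=1$ in (\ref{loopeq}), at $y$ and at $2y$. By (\ref{tight}) and $\av{\Pi_+}\le p$, the finite quantity $X=\av{h(y)^2+h(2y)^2}$ satisfies $X\le C+o(X)$. Hence $\av{h(y)^2}\le C$ and $\av{\xi(y)^2}\to0$, so the right side of (\ref{loopeq}) is $o(1)$. Moreover, $|\partial W/\partial\zeta_+|\le Cp\,(\kappa^{-1}+\kappa^{-1/2}\xi(y))$. Using (\ref{ibp}), we conclude that
\begin{equation}\label{loop2}
\big\langle f(t,h(y))\,\big(h(y)^2-t-y-\theta/y\big)\big\rangle
\end{equation}
is at most $o(1)$ if $f\ge0$, and tends to zero if $f(-2,\cdot)=0$.

Choose $y=\sqrt\theta$ and $f\ge0$ depending only on $t$ and supported in $t<-2\sqrt\theta$. We find that $\mu(t\le-2\sqrt\theta-\delta)\to0$ for every $\delta>0$.

The variables $t$ and $h(y)$, $y\in\mathbb Q_{>0}$, are tight. Consider any subsequential limit of their joint law. In the limit, $t\ge-2\sqrt\theta>-2$, and $h$ extends to a nonincreasing convex function on $(0,\infty)$, which is therefore continuous. Compactly supported $f$ in (\ref{loop2}) show that, almost surely,
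$$h(y)^2=(t+2\sqrt\theta)+\frac{(y-\sqrt\theta)^2}{y},\qquad y>0 .$$
If $t+2\sqrt\theta>0$, then $h$ has constant sign, and $h^2$ is monotone. The right side is not monotone. Hence $t=-2\sqrt\theta$.
\end{proof}

\subsection{The law of one row}

Put
$$\ell_0=1+N\eps^2,\qquad \ell=\log^2N+N\eps^2,\qquad b=\ell/N .$$
Since $N\ge\eps^{-3/2}$, we have $L\le\sqrt\ell$ and
\begin{equation}\label{b}
\eps^2\le b\le3L^2\eps^{3/2}.
\end{equation}

We begin with a tail bound for $\Pi_\tau$. Fix $A$ and $u\ge8p$, and let $d=\sqrt{w/u}$. If $\Pi_\tau\ge u$ at a point $\zeta$, then $\zeta$ lies at or to the left of the point $\zeta^*$ where $\Pi_\tau=u$. We have $\zeta^*-\lambda_1(\tau A)\ge d$, so $\Pi_\tau\ge u/4$ up to $\zeta^*+d$. Thus the density of $\zeta_\tau$ at $\zeta+d$ is at least $e^{du/8}$ times its density at $\zeta$, and
\begin{equation}\label{Pitail}
\mu(\Pi_\tau\ge u)\le\exp(-\sqrt{wu}/8),\qquad u\ge8p.
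\end{equation}
So the moments of $\Pi_\tau$, like those of $t_\tau$ and $a_{ij}$, grow at most polynomially. In expectations of quantities bounded by polynomials in these variables and $N$, we shall freely insert or remove indicators of events of overwhelming probability.

By (\ref{Zrough}), $H\le\kappa/\eta$ with overwhelming probability. Together with (\ref{Pitail}), this shows that the event
$$\cG_0=\Omega\cap\big\{|t_\tau|\le C/\eta,\ \ m_\tau(\zeta_\tau)\le1+C\eta^4,\ \ \Pi_\tau\le8p+N\ \text{ for }\tau\in J\big\}$$
holds with overwhelming probability. On $\cG_0$, the bound (\ref{mlow}) gives
\begin{equation}\label{m1}
m_\tau(\zeta_\tau+v)=1+O(\eta^4)\quad(0\le v\le\sqrt\eps),\qquad \|R_\tau\|\le C\eta^4N .
\end{equation}
The second estimate follows from the first, since $\|R_\tau\|-\eps^{-1/2}\le N(m_\tau(\zeta_\tau)-m_\tau(\zeta_\tau+\sqrt\eps))$. By convexity, (\ref{mlow}) and (\ref{mup}), we also have on $\cG_0$
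\begin{equation}\label{G2}
\Tr G^2\le\frac{2N}{y\eps}\big(m_+(z-y\eps/2)-m_+(z)\big)\le C\eta^7N/\eps .
\end{equation}

Fix an index $i$, which we suppress in the notation. Let $x=(a_{ij})_{j\ne i}$, and let $A'$ be $A$ without its $i$-th row and column. Let $R'_\tau$, $G'$, $m'_\tau$ be the corresponding quantities for $A'$, with traces still normalized by $1/N$. The Schur complement formula gives
\begin{align}
s_\tau&:=\frac1{(R_\tau)_{ii}}=\zeta_\tau-\tau A_{ii}-\frac{x^TR_\tau'x}N,\label{s}\\
D_\tau&:=w(\Tr R_\tau-\Tr R_\tau')=w\frac{(R_\tau^2)_{ii}}{(R_\tau)_{ii}}=\frac w{s_\tau}\Big(1+\frac{x^TR_\tau'^2x}N\Big).\label{D}
\end{align}
Let $\cF_i$ be the $\sigma$-algebra generated by $A'$ and the $t_\tau$. Given $\cF_i$, the $\mu$-law of the row $(a_{ii},x)$ has density proportional to $e^{-D}$ with respect to $\Pb$. Here $D=\sum_{\tau\in J}D_\tau$, and $D=+\infty$ if some $s_\tau\le0$.

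Let $\cG_i\in\cF_i$ be the event that, for $\tau\in J$, we have $|t_\tau|\le C/\eta$ and $w\Tr R_\tau'^2\le8p+N$, and (\ref{m1}) holds for $A'$. By interlacing, $0\le(m_\tau-m'_\tau)(\zeta_\tau+v)\le1/(Nv)$, and the constants can be chosen so that $\cG_0\subset\cG_i$.

Suppose that $\cG_i$ holds and the row is drawn from $\Pb$. Then $s_\tau$ has mean $1+o(1)$ and variance $O(\eta^4)$, while $w(1+x^TR_\tau'^2x/N)$ has mean $O(\ell_0)$. So $D\le C\ell_0$ with probability at least $1/2$. It follows that
\begin{equation}\label{dens}
\text{on }\cG_i,\text{ the conditional density of the row is at most }e^{C\ell_0-D}.
\end{equation}
Combining this with (\ref{HW}), we get on $\cG_i$, for every $\cF_i$-measurable matrix $M$,
\begin{equation}\label{second}
\av{(x^TMx-\Tr M)^2\mid\cF_i}\le C\big(\ell_0\|M\|_{HS}^2+\ell_0^2\|M\|^2\big),\qquad \av{a_{ii}^2\mid\cF_i}\le C\ell_0 .
\end{equation}

\begin{lemma}\label{row}
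With overwhelming probability, for all $i$, $j$ and $\tau\in J$,
\begin{equation}\label{good}
|a_{ij}|\le C\sqrt\ell,\qquad D_\tau\le C\ell,\qquad s_\tau=1+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from (\ref{dens}), since $\ell\ge\max(\ell_0,\log^2N)$. For the third, let $v=\eta^2w/\ell\le\sqrt\eps$ and $M=(\zeta_\tau+v-\tau A')^{-1}$. On $\cG_i$ we have $\|M\|\le1/v$ and $\|M\|_{HS}^2\le2N/v$. By (\ref{b}), $\ell/(Nv)=\eta^3b^2/\eps^3\le\eta^2$. So (\ref{HW}) with $u=C\ell$ and (\ref{dens}) give $x^TMx/N=1+O(\eta)$ with overwhelming probability. Since $0\le R'_\tau-M\le vR_\tau'^2$,
$$0\le x^T(R'_\tau-M)x/N\le vs_\tau D_\tau/w\le C\eta^2s_\tau .$$
Substituting into (\ref{s}) gives $s_\tau=1+O(\eta)$.
\end{proof}

Let $\cG$ be the intersection of $\cG_0$ with the event of Lemma \ref{row}. For a quantity $X$ that depends on the row $i$, we write
$$\Av X=\frac1N\sum_{i=1}^N\av{1_\cG X}.$$
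Let $U=N\eps^2+\sum_{\tau\in J}(\Pi_\tau/N+D_\tau)$. By (\ref{D}), (\ref{good}) and $\av{\Pi_\tau}\le p$,
\begin{equation}\label{sumrule}
\sum_iD_\tau=(1+O(\eta))\Pi_\tau\quad\text{on }\cG,\qquad \Av U\le CN\eps^2 .
\end{equation}

\subsection{The Hessian of the barrier}

We regard $D$ as a function of $x$, and write $g=\nabla D(x)$ and $B=\nabla^2D(x)$. The matrix $B$ is positive semidefinite, because $\Tr R_\tau$ is a convex function of $A$.

\begin{lemma}\label{hess}
On $\cG$ we have $|B_{jk}|\le Cb$, $|g_j|\le Cb\sqrt N$, $\Tr B\le CU$, and
\begin{equation}\label{GB}
\Tr G'B=\frac{2\Pi_+}{Ny\eps}+O(\eta U/\eps).
\end{equation}
If $\cG$ holds and $\tilde x$ differs from $x$ in at most two coordinates, by at most $r=O(\sqrt\ell)$, then $D(\tilde x)<\infty$ and
\begin{equation}\label{stab}
|\partial_j\partial_kD(\tilde x)-B_{jk}|\le Crb/\sqrt N .
\end{equation}
Finally,
\begin{equation}\label{virial}
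\Av{\Tr B-x\cdot g}=O(\eta N\eps^2).
\end{equation}
\end{lemma}

\begin{proof}
We treat one $\tau$ at a time and omit the subscript. Let $Q=\frac2{Ns}(wR'^2+DR')$, $\phi=R'x$ and $\chi=wR'^2x$. Differentiating (\ref{D}) gives $\nabla D=Qx$ and
\begin{equation}\label{Hess}
\nabla^2D-Q=\frac2{Ns}\big(\phi\,(Qx)^T+(Qx)\,\phi^T\big)=\frac4{N^2s^2}\big(\phi\chi^T+\chi\phi^T+2D\phi\phi^T\big).
\end{equation}
On $\cG$ we have $R_{jj}\le2$ and $w(R^2)_{jj}\le C\ell$ for all $j$. The identity $R'e_j=Re_j-(R_{ij}/R_{ii})Re_i$ then gives $|R'_{jk}|\le2$ and $w|(R'^2)_{jk}|\le C\ell$. By (\ref{s}) and (\ref{D}),
$$x^TR'x=N(1+O(\eta)),\qquad wx^TR'^2x=N(sD-w).$$
Hence $|\phi_j|\le C\sqrt N$ and $|\chi_j|\le C\ell\sqrt N$ by the Cauchy--Schwarz inequality. This proves the bounds on $B_{jk}$ and $g_j$. When $x$ is replaced by $\tilde x$, the quantities $s$, $D$, $\phi_j$, $\chi_j$ change by at most $Cr/\sqrt N=o(1)$ times $1$, $\ell$, $\sqrt N$, $\ell\sqrt N$, respectively. This proves (\ref{stab}).

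Next, (\ref{D}) and (\ref{m1}) give $0\le\Pi-w\Tr R'^2=-\partial D/\partial\zeta\le2\|R\|D\le C\eta^4ND$. Since $w\le\eta N\eps^2$, it follows that
$$\Tr Q=2\Pi/N+2D+O(\eta U),\qquad x^TQx=4D+O(\eta U).$$
Moreover, $|\phi|^2\le\|R'\|\,x^TR'x\le C\eta^4N^2$ and $|Qx|^2\le\Tr Q\cdot x^TQx\le CU^2$. So the matrix (\ref{Hess}) has trace norm $O(\eta^2U)$. This gives $\Tr B\le CU$ and
$$\Tr B-x\cdot g=2\sum_{\tau\in J}(\Pi_\tau/N-D_\tau)+O(\eta U).$$
Now (\ref{virial}) follows from (\ref{sumrule}).

The same trace norm bound allows us to replace $B$ by $\sum_\tau Q_\tau$ in (\ref{GB}). For $\tau=+$ we use the identity $y\eps G'R'_+=R'_+-G'$. With (\ref{m1}) for $A'$, it gives $\Tr G'R_+'\le C\eta^4N/\eps$. It also gives
$$y\eps\,w\Tr G'R_+'^2=w\Tr R_+'^2-w\Tr G'R'_+=\Pi_++O(\eta NU),$$
because $w\Tr G'R'_+\le(\Pi_+\,w\Tr G^2)^{1/2}\le C\eta(\Pi_+N^2\eps^2)^{1/2}$ by (\ref{G2}). Thus $\Tr G'Q_+$ equals the right side of (\ref{GB}). For $\tau=-$, the identity $(z+\zeta_-)G'R'_-=G'+R'_-$ gives $\Tr G'R'_-\le CN$ and $w\Tr G'R_-'^2\le CNU$. So $\Tr G'Q_-=O(U)$.
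\end{proof}

\subsection{Resampling the entries}

Call $j\ne i$ \emph{small} if $|x_j|\le L$, and \emph{large} otherwise. Let $\nu_j$ be the $\mu$-law of $x_j$ given the $t_\tau$, all other entries, and $x_j1_{|x_j|>L}$. Let $\bar x_j$ be its mean and $T_j$ its variance. For large $j$ we have $\bar x_j=x_j$ and $T_j=0$. For every integrable $\varphi$,
\begin{equation}\label{stein}
\av{(x_j-\bar x_j)\varphi}=\av{\Cov_{\nu_j}(x_j,\varphi)}.
\end{equation}
We first show that most entries are almost unaffected by the wall.

\begin{lemma}\label{fisher}
We have $\Av{|\bar x|^2}=o(N\eps^2)$ and $\Av{\sum_j(T_j-1)^2}=o(N\eps^2)$.
\end{lemma}

\begin{proof}
Suppose that $\cG$ holds and $j$ is small. Let $P_j$ be the law of $a_{ij}$ under $\Pb$, and let $\psi$ be the logarithm of the moment generating function of $P_j$ conditioned on $[-L,L]$. Then
$$\psi'(0)=O(\eps^{10}),\qquad\psi''(0)=1+O(\eps^{10}),\qquad 0\le\psi''\le L^2,\qquad|\psi'''|\le2L\psi''.$$
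Put $\beta=\psi'(-g_j)-\psi'(0)$. It has the sign of $-g_j$, and $c\min(|g_j|,1/L)\le|\beta|\le L^2|g_j|$. By Lemma \ref{hess}, $D(x+ue_j)=D(x)+g_ju+O(L^2b)$ for $|u|\le2L$. Hence $|\bar x_j-\beta|\le C_2L^3b$ and $T_j=\psi''(-g_j)+O(L^4b)$. It follows that
\begin{equation}\label{onesite}
|T_j-1|\le2L|\bar x_j|+CL^4b,\qquad \bar x_j^2\le-5L^2g_j\bar x_j+CL^8b^2 .
\end{equation}
For the second inequality, note that $-g_j\bar x_j\ge\beta^2/(2L^2)$ if $|\beta|\ge2C_2L^3b$, and that otherwise $g_j$ and $\bar x_j$ are both $O(L^3b)$. The first inequality holds trivially for large $j$ as well.

Apply (\ref{stein}) with $\varphi$ equal to $g_j$ truncated at $\pm N$. On $\cG$ the truncation has no effect, and the covariance equals $T_jB_{jj}+O(L^3b/\sqrt N)$ by (\ref{stab}). Summing over $j$, we get
\begin{equation}\label{fish}
-\Av{\textstyle\sum_{j\text{ small}}g_j\bar x_j}=\Av{\Tr B-x\cdot g+\textstyle\sum_j(T_j-1)B_{jj}+\sum_{j\text{ large}}x_jg_j}+O(L^3b\sqrt N).
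\end{equation}

To bound the sum over large $j$ from above, fix all variables except $x_j$, and suppose that $\cG$ holds for some value of $x_j$. Let $F(r)$ be the value of $D$ at $x_j=r$. By Lemma \ref{hess}, $0\le F''\le Cb$ on an interval that contains $[-L,L]$ and all values of $x_j$ for which $\cG$ holds. On one of the intervals $[-L,0]$ and $[0,L]$ we have $F\le F(0)+1$. By (\ref{H}), each of them has $P_j$-measure at least $c$. So on $\cG$ the conditional density of $x_j$ with respect to $P_j$ is at most
$$Ce^{F(0)-F(r)}\le Ce^{-rF'(r)+Cbr^2}.$$
Since $ue^{-u}\le1$, we obtain $\av{1_\cG1_{|x_j|>L}\,x_jg_j}\le C\int_{|r|>L}e^{Cbr^2}P_j(dr)\le\eps^{10}$.

By (\ref{onesite}), $\sum_j(T_j-1)B_{jj}\le CLb\sqrt N|\bar x|+CL^4Nb^2$. By (\ref{trace}), the large $j$ contribute at most $N\eps^{2.88}$ to $\Av{|\bar x|^2}$. Combining these bounds with (\ref{b}), (\ref{virial}), (\ref{onesite}) and (\ref{fish}), we find
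$$\Av{|\bar x|^2}\le CL^2\eta N\eps^2+CL^3b\sqrt N\,\Av{|\bar x|^2}^{1/2}.$$
Thus $\Av{|\bar x|^2}\le CL^2\eta N\eps^2$. By (\ref{onesite}), $\Av{\sum_j(T_j-1)^2}\le CL^4\eta N\eps^2$.
\end{proof}

We can now compute the effect of the wall on the quadratic form $Y=(x^TG'x-\Tr G')/N$.

\begin{lemma}\label{cov}
For each $i$, let $W'$ be an $\cF_i$-measurable variable with $|W'|\le C$. Then
$$\Av{W'Y}=-\frac{\theta\eps}{yp}\Av{W'\Pi_+}+o(\eps).$$
\end{lemma}

\begin{proof}
Both $W'$ and $G'$ are $\cF_i$-measurable. For $j\ne k$, we may replace $x_k$ by $\bar x_k$ in $\av{W'G'_{jk}x_jx_k}$ and then apply (\ref{stein}) in the coordinate $j$. For $j=k$, we may replace $x_j^2$ by $\bar x_j^2+T_j$. Therefore
\begin{equation}\label{expand}
N\av{W'Y}=\Big\langle W'\Big(\bar x^TG'\bar x+\sum_jG'_{jj}(T_j-1)+\sum_{j\ne k}G'_{jk}\Cov_{\nu_j}(x_j,\bar x_k)\Big)\Big\rangle .
\end{equation}
We insert $1_\cG$ and average over $i$. On $\cG$ we have $\|G'\|\le C/\eps$ and $G'_{jj}\le2$. So the first two terms contribute $o(N\eps)$ by Lemma \ref{fisher}.

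Suppose that $\cG$ holds and that $j\ne k$ are small. For complex $\lambda$, let
$$\Psi_k(\lambda)=\int re^{\lambda r}\nu_k(dr)\Big/\int e^{\lambda r}\nu_k(dr).$$
This function is analytic and bounded by $CL$ for $|\lambda|\le1/(2L)$, and $\Psi_k'(0)=T_k$. Change $x_j$ to $x_j+u\in[-L,L]$. By (\ref{stab}), this multiplies $\nu_k(dr)$ by $\exp(-B_{jk}ur+O(L^3b/\sqrt N))$, up to normalization. Hence $\bar x_k$ becomes $\Psi_k(-B_{jk}u)+O(L^4b/\sqrt N)$. Expanding $\Psi_k$ in its Taylor series, we obtain
\begin{equation}\label{series}
\Cov_{\nu_j}(x_j,\bar x_k)=-T_jB_{jk}T_k+\sum_{n\ge2}\alpha_{j,n}(B_{jk})^n\beta_{k,n}+O(L^5b/\sqrt N).
\end{equation}
Here $\beta_{k,n}=\Psi_k^{(n)}(0)/n!$, and $\alpha_{j,n}$ is the covariance of $r$ and $(x_j-r)^n$ under $\nu_j(dr)$. Each coefficient depends on only one of the indices $j$, $k$, and is bounded by $(CL)^{n+1}$. Formula (\ref{series}) remains true when $j$ or $k$ is large, since the covariance and the corresponding coefficients then vanish.

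We sum (\ref{series}) against $G'_{jk}$. Since $\sum_{j,k}|G'_{jk}|\le N(\Tr G^2)^{1/2}$, the remainder contributes $O(L^7\eta^{7/2}N\eps)$ by (\ref{b}) and (\ref{G2}). By the Schur product theorem, the matrix with entries $(B_{jk})^n$ is positive semidefinite. Its trace norm therefore equals its trace, which is at most $N(Cb)^n$. Consequently,
$$\sum_{n\ge2}\Big|\sum_{j\ne k}G'_{jk}\,\alpha_{j,n}(B_{jk})^n\beta_{k,n}\Big|\le2\|G'\|\sum_{n\ge2}(CL)^{2n+2}N(Cb)^n\le\frac{CL^6Nb^2}\eps=o(N\eps).$$

With $T=\operatorname{diag}(T_j)$, the first term of (\ref{series}) contributes $-\Tr G'TBT+O(L^4Nb)$, and $L^4Nb=o(N\eps)$. Let $\Theta=\|(T-1)B^{1/2}\|_{HS}^2=\sum_j(T_j-1)^2B_{jj}$. The trace norm of $TBT-B$ is at most $2(\Theta\Tr B)^{1/2}+\Theta$. We know that $\Av\Theta=o(N\eps^2)$ and $\Av{\Tr B}=O(N\eps^2)$. So replacing $TBT$ by $B$ costs $o(N\eps)$. We have shown that
$$N\Av{W'Y}=-\Av{W'\Tr G'B}+o(N\eps),$$
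and the lemma follows from (\ref{GB}) and (\ref{sumrule}).
\end{proof}

\subsection{The proof of Lemma \ref{loop}}

Write $m=m_+(z)$, $h=h(y)$ and $\xi=\xi(y)$. For the row $i$, put
$$\Delta=m-m'_+(z)=\frac{(G^2)_{ii}}{NG_{ii}}=\frac{G_{ii}}N\Big(1+\frac{x^TG'^2x}N\Big).$$
By interlacing, $0\le\Delta\le1/(Ny\eps)$. On $\cG$ we have $1/3\le1/(z-A_{ii})\le G_{ii}\le2$.

We apply (\ref{second}) with $M=G'$ and $M=G'^2$. Note that $\ell_0^2/(N\eps)^2=o(\eps)$. By (\ref{G2}), $\ell_0\Tr G^2/N^2\le\eps\xi+o(\eps)$ on $\cG$. Also, $\ell_0\Tr G'^4\le(\Tr G^2)^2+\ell_0^2\|G\|^4$. Hence
\begin{equation}\label{errors}
\Av{Y^2+A_{ii}^2}\le C\eps\av\xi+o(\eps),\qquad \Av{\Delta^2}\le C\eps^2\av{\xi^2}+o(\eps^2).
\end{equation}

The Schur complement formula reads $1/G_{ii}=z-m-E_i$, where $E_i=A_{ii}+Y-\Delta$. The number $m$ is the average of the $G_{ii}$. By Taylor's formula, on $\cG$ the average of the $1/G_{ii}$ is $1/m+O(N^{-1}\sum_iE_i^2)$. Since $m+1/m-z=\eps(h^2/m-t_+-y)$, we obtain
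\begin{equation}\label{sce}
\eps\Big(\frac{h^2}m-t_+-y\Big)=-\frac1N\sum_iE_i+O\Big(\frac1N\sum_iE_i^2\Big).
\end{equation}
On $\cG$ we have $m=1+o(1)$, the average of the $A_{ii}$ is $o(\eps)$ by (\ref{trace}), and the average of $\Delta$ is at most $3\eps\xi$. We multiply (\ref{sce}) by $1_\cG W/\eps$ and take expectations. By (\ref{errors}),
\begin{equation}\label{last}
\av{W(h^2-t_+-y)}=-\eps^{-1}\Av{WY}+O(\av{\xi+\xi^2})+o(1+\av{h^2}).
\end{equation}

Finally, let $W'=f(t_+,(m'_+(z)-1)/\sqrt\eps)$. This variable is $\cF_i$-measurable, and
$$|W-W'|\le C\Delta/\sqrt\eps\le C/\sqrt\kappa .$$
Thus $|W-W'|\,|Y|\le C(\Delta^2/\eps+Y^2)$, and by (\ref{errors}) we may replace $W$ by $W'$ on the right side of (\ref{last}). Lemma \ref{cov} and the bound $\av{\Pi_+}\le p$ give
$$-\eps^{-1}\Av{W'Y}=\frac\theta{yp}\Av{W'\Pi_+}+o(1)=\frac\theta{yp}\av{W\Pi_+}+o(1).$$
This proves (\ref{loopeq}), and with it Proposition \ref{lln} and Theorems \ref{mt} and \ref{mt2}. \qed

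\end{document}
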